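\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmb}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{conjectureb}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remarkb}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\La}{\Lambda}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}

\title[Power-Law Bounds for the Critical Random-Cluster Model]{Power-Law Bounds for the Critical Random-Cluster Model with $1<q<2$ in Every Dimension}
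\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the one-arm probability of the critical random-cluster model on $\Z^d$ decays at least polynomially, uniformly in the boundary conditions, for every $d\geq 2$ and $1<q<2$. We deduce power-law upper bounds on the critical cluster volume, the percolation probability, the susceptibility and the correlation length. The result is new for $d\geq3$, where the best previous bound was logarithmic.
\end{abstract}

\maketitle

\section{Introduction}

The \textbf{random-cluster model} on a finite graph $G=(V,E)$, with edge parameters $p_e\in[0,1]$ and cluster weight $q\geq1$, is the probability measure
\[
\phi_G(\omega)\propto q^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),\qquad \omega\subseteq E.
\]
The edges of $\omega$ are called \textbf{open}, the components of $(V,\omega)$ are called \textbf{clusters}, and $k(\omega)$ is the number of clusters. We write $A\lr B$ if some cluster meets both $A$ and $B$. The case $q=1$ is Bernoulli percolation, and the case $q=2$ represents the Ising model.

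Let $\La_n=\{-n,\dots,n\}^d$ and $\partial\La_n=\{x\in\Z^d:\|x\|_\infty=n\}$, and give every edge of $\Z^d$ the same parameter $p$. The \textbf{free} measure $\phi^0_{U,p}$ is the random-cluster measure on the subgraph induced by a finite set $U\subset\Z^d$. The \textbf{wired} measure $\phi^1_{\La_n,p}$ is defined in the same way, except that all the clusters meeting $\partial\La_n$ are counted as one. We denote the limits of these measures as $\La_n\uparrow\Z^d$ by $\phi^0_p$ and $\phi^1_p$; see \cite{Grimmett} for background. The \textbf{one-arm probability}
\[
\pi_p(n)=\phi^1_{\La_n,p}(0\lr\partial\La_n)
\]
decreases to $\theta(p)=\phi^1_p(0\lr\infty)$ as $n\to\infty$, and the \textbf{critical probability} $p_c=\sup\{p:\theta(p)=0\}$ lies in $(0,1)$ when $d\geq2$.

The phase transition is said to be continuous if $\theta(p_c)=0$, and in that case one wants to know how fast $\pi_{p_c}(n)$ decays. In two dimensions the decay is polynomial for $1\leq q\leq4$ \cite{DST}, and the transition is discontinuous for $q>4$ \cite{DGHMT}. It is discontinuous in every dimension when $q$ is large \cite{LMMRS}. For $1\leq q\leq 2$, the predicted existence of critical exponents leads to the following conjecture.

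\begin{conjectureb}
Let $d\geq2$ and $1\leq q\leq2$. Then $\pi_{p_c}(n)$ decays at least as fast as a negative power of $n$.
\end{conjectureb}

For $d\geq3$, this has been established at the two endpoints of the interval. When $q=2$, continuity is due to Aizenman, Duminil-Copin, and Sidoravicius \cite{ADS}, and polynomial decay was obtained with tools specific to the Ising model by van Engelenburg, Garban, Panis, and Severo \cite{EGPS} for $d\geq4$ and by Pei \cite{Pei} for $d=3$. When $q=1$, Kozma and Nitzan \cite{KN} reduced continuity to a correlation inequality that was proved in 2026 \cite{Leder,OpenAI}. Polynomial decay was then proved by Feng \cite{Feng}, who also reports an independent preprint of Demin.

Less is known for $1<q<2$, where the model has neither independence nor reflection positivity \cite{Biskup}. Jiang, Lang, and Sun \cite{JLS} extended the Kozma--Nitzan inequality to all $q\geq1$. Wu and Yang \cite{WY} recently proved that $\theta(p_c)=0$ for $1<q<2$ and $d\geq3$, and stated in \cite[Remark 4.1]{WY} that their argument can be refined to give $\pi_{p_c}(n)\leq C(\log n)^{-\alpha}$. In this paper we prove the conjecture throughout this range.

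\begin{thm}\label{thm:main}
Let $d\geq2$ and $1<q<2$. Then there exist $\alpha>0$ and $C<\infty$ such that
\[
\phi^1_{\La_n,p_c}(0\lr\partial\La_n)\leq Cn^{-\alpha}
\]
for all $n\geq1$.
\end{thm}

Since the wired measure is maximal, the same bound holds under every boundary condition.

We deduce Theorem \ref{thm:main} from the following estimate, which says that at every scale some fixed path has a uniformly positive chance of missing a large target. An \textbf{arm of radius $s$} is a self-avoiding lattice path in $\La_s$ from $0$ to $\partial\La_s$. Arms are deterministic and need not be open, and in connection events we identify a path with its vertex set. Let
\[
F_s=\{3ds\}\times\{0,\dots,3ds\}^{d-1},\qquad Q_s=F_s+\La_s,
\]
and define
\[
\eps_p(s)=\max\bigl\{\phi^0_{\La_{4ds},p}(\gamma\nlr Q_s):\gamma\text{ is an arm of radius }s\bigr\}.
\]

\begin{thm}\label{thm:miss}
Let $d\geq2$ and $1<q<2$. Then there exists $\delta>0$ such that $\eps_{p_c}(s)\geq\delta$ for all $s\geq1$.
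\end{thm}

The overall strategy is that of Feng \cite{Feng} for $q=1$: one compares a long open cluster with a fixed path, and shows by a second moment argument that fixed paths are well connected at scales where the one-arm probability is almost constant. The proof in \cite{Feng} uses independence, and we need three additional arguments. First, we extend Feng's path comparison inequality to $1<q<2$ (Lemma \ref{lem:path}), by combining the separation inequality of Wu and Yang \cite{WY} with two applications of an inequality of van den Berg, H\"aggstr\"om, and Kahn \cite{BHK}. Second, we replace the exploration scheme of \cite{KN} by a recursion for $\eps_p(s)$ that involves only increasing events and free measures (Lemma \ref{lem:renorm}). Third, we apply the square-root trick to the boundary conditions of a box as well as to its interior, which removes the need for a mixing estimate.

\begin{remarkb}
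The separation inequality of \cite{WY} is the only place where the hypothesis $q<2$ enters. The exponent $\alpha$ that we obtain is very small, and it tends to zero as $q\uparrow2$.
\end{remarkb}

Together with the work of Duminil-Copin, Raoufi, and Tassion \cite{DRT}, Theorem \ref{thm:main} gives power-law bounds on the other standard quantities. Let $K$ be the cluster of the origin. For $p<p_c$, the \textbf{susceptibility} is $\chi(p)=\phi^1_p[|K|]$, and the \textbf{correlation length} is defined by $\xi(p)^{-1}=\liminf_{n\to\infty}-\frac1n\log\phi_p^1(0\lr\partial\La_n)$.

\begin{corollary}\label{cor:exponents}
Let $d\geq2$ and $1<q<2$. Then there exist $\alpha>0$ and $C<\infty$ such that
\begin{enumerate}
\item $\phi^1_{p_c}(|K|\geq n)\leq Cn^{-\alpha/d}$ for $n\geq1$, and $\phi^1_{p_c}(0\lr x)\leq C\|x\|_\infty^{-2\alpha}$ for $x\neq0$;
\item $\theta(p)\leq C(p-p_c)^{\alpha/d}$ for $p>p_c$;
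\item $\chi(p)\leq C(p_c-p)^{-d/\alpha}$ and $\xi(p)\leq C(p_c-p)^{-2/\alpha}$ for $p<p_c$.
\end{enumerate}
\end{corollary}

\section{Proof}

Fix $d\geq2$ and $1<q<2$. Unless stated otherwise, constants depend only on $d$ and $q$. We write $\La_n(x)=x+\La_n$ and $\partial\La_n(x)=x+\partial\La_n$, and let $\Sym$ be the group of signed permutations of the coordinates. We abbreviate
\[
\pi(n)=\pi_{p_c}(n),\qquad \psi(n)=\phi^0_{p_c}(0\lr\partial\La_n),
\]
with $\pi(0)=1$. If $W$ is a nonempty set of vertices of a finite graph $G$, let $N_W(\omega)$ be the number of clusters meeting $W$, and let $\phi^W_G$ be the probability measure proportional to $q^{-N_W}\phi_G$. This is the random-cluster measure on the graph $G/W$ in which $W$ is identified to a single vertex.

We will use the following standard facts \cite[Chapters 3 and 4]{Grimmett}, often without comment. Random-cluster measures satisfy the FKG inequality, also after conditioning on the states of some edges. In particular, $\phi_G^W$ stochastically dominates $\phi_G$. The conditional law of the edges of a subgraph $H$, given all the other edges, is stochastically increasing in those other edges and dominates $\phi_H$. If $H$ is a box in $\Z^d$, this conditional law is dominated by the wired measure on the box. The last two bounds also hold under $\phi^0_p$ and $\phi^1_p$.

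We also need the following results.

\begin{thmb}[Wu and Yang {\cite[Theorem 1.2 and Lemma 2.1]{WY}}]
Let $1<q<2$ and $\kappa=((2-q)/500)^2$. Let $G$ be a finite graph with arbitrary edge parameters, let $a,b$ be distinct vertices, and let $S,W$ be sets of vertices with $W\neq\emptyset$. Then
\begin{align}
\phi_G\bigl(a\nlr b,\ S\nlr\{a,b\}\bigr)&\leq\phi_G(a\nlr b)\,\phi_G\bigl(S\nlr\{a,b\}\bigr)^\kappa,\label{eq:sep}\\
\phi_G(S\nlr W)&\leq\phi_G^W(S\nlr W)^\kappa.\label{eq:unwire}
\end{align}
\end{thmb}

Inequality \eqref{eq:sep} is the case of \cite[Theorem 1.2]{WY} in which a cluster is declared large when it contains $a$ or $b$. Since $(1-x)^\kappa\leq1-\kappa x$, it follows from \eqref{eq:unwire} that
\begin{equation}\label{eq:compare}
\kappa\pi(n)\leq\phi^0_{\La_n,p_c}(0\lr\partial\La_n)\leq\psi(n)\leq\pi(n).
\end{equation}

For a set of vertices $X$, let $\mathcal C_X$ be the set of open edges in the clusters that meet $X$.

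\begin{thmb}[van den Berg, H\"aggstr\"om, and Kahn {\cite[Theorem 2.1]{BHK}}]
Let $q\geq1$, and let $X,Y$ be disjoint sets of vertices of a finite graph $G$ with $\phi_G(X\nlr Y)>0$. Then any two functions of $(\mathcal C_X,\mathcal C_Y)$ that are increasing in $\mathcal C_X$ and decreasing in $\mathcal C_Y$ have nonnegative covariance under $\phi_G(\,\cdot\mid X\nlr Y)$.
\end{thmb}

We call this the BHK inequality. By continuity, edge parameters equal to $0$ or $1$ are allowed in it.

\begin{thmb}[Duminil-Copin, Raoufi, and Tassion {\cite{DRT}}]
Let $q\geq1$ and $p<p_c$. Then $\pi_p(n)$ decays exponentially in $n$.
\end{thmb}

The link between Theorems \ref{thm:main} and \ref{thm:miss} is the following proposition.

\begin{prop}\label{prop:flat}
For every $\delta\in(0,1)$ there exist $\alpha\in(0,1/4]$ and $M<\infty$ with the following property. If some integer $N\geq M$ satisfies
\begin{equation}\label{eq:record}
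j^\alpha\psi(j)\leq N^\alpha\psi(N)\qquad\text{for all }1\leq j\leq N,
\end{equation}
then $\eps_{p_c}(s)\leq\delta/2$ for some $s\geq1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} given Theorem \ref{thm:miss} and Proposition \ref{prop:flat}]
Take $\delta\in(0,1)$ from Theorem \ref{thm:miss}, and then $\alpha$ and $M$ from Proposition \ref{prop:flat}. Given $n\geq 1$, let $N$ maximize $j^\alpha\psi(j)$ over $1\leq j\leq n$. Then $N$ satisfies \eqref{eq:record}, so Theorem \ref{thm:miss} forces $N<M$. Thus $n^\alpha\psi(n)\leq M^\alpha$, and \eqref{eq:compare} gives $\pi(n)\leq\kappa^{-1}M^\alpha n^{-\alpha}$.
\end{proof}

We now turn to Theorem \ref{thm:miss}. The first two lemmas hold on an arbitrary finite graph $G$ with arbitrary edge parameters.

\begin{lem}\label{lem:colour}
Let $W,A,T$ be sets of vertices with $W\neq\emptyset$. Let $N_{W,A}(\omega)$ be the number of clusters that meet $W$ but not $A$, and let $\nu$ be the probability measure proportional to $2^{N_{W,A}}q^{-N_W}\phi_G$. Then
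\[
\nu(W\nlr T)\leq\phi^W_G(W\nlr T)^{\kappa/2}.
\]
\end{lem}

\begin{proof}
As in \cite{Feng,WY}, form a graph $H$ by adding two new vertices $a$ and $b$ to $G$, and joining each of them to every vertex of $W$ by an edge of parameter $z\in(0,1)$. Set
\[
\mu=\phi_H(\,\cdot\mid a\nlr b),\qquad \mathcal A=\{b\nlr A\},\qquad \mathcal V=\{a\nlr T\}\cap\{b\nlr T\}.
\]
Every event on which we condition below has positive probability, since it occurs when all the new edges are closed.

We bound $\mu(\mathcal V\mid\mathcal A)$ in two ways. The BHK inequality with $X=\{a\}$ and $Y=\{b\}$ shows that $\{a\lr T\}$ and $\mathcal A$ are positively correlated under $\mu$. Using the symmetry between $a$ and $b$, we get
\[
\mu(\mathcal V\mid\mathcal A)\leq\mu(a\nlr T\mid\mathcal A)\leq\mu(a\nlr T)=\mu(b\nlr T).
\]
The BHK inequality with $X=T\cup\{a\}$ and $Y=\{b\}$ shows that the same two events are positively correlated under $\mu(\,\cdot\mid b\nlr T)$. Hence
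\[
\mu(\mathcal V\mid\mathcal A)\leq\mu(a\nlr T\mid b\nlr T,\ \mathcal A)\leq\mu(a\nlr T\mid b\nlr T)=\frac{\mu(\mathcal V)}{\mu(b\nlr T)}.
\]
Multiplying the two bounds and applying \eqref{eq:sep} gives
\begin{equation}\label{eq:square}
\mu(\mathcal V\mid\mathcal A)^2\leq\mu(\mathcal V)\leq\phi_H(\mathcal V)^\kappa.
\end{equation}

Now let $z\uparrow1$, so that $\phi_H(\mathcal V)\to\phi^W_G(W\nlr T)$. On the event $\{a\nlr b\}$, each vertex of $W$ has at most one open new edge. The measure $\mu(\,\cdot\mid\mathcal A)$ therefore concentrates on the configurations in which each vertex of $W$ has exactly one. Such a configuration lies in $\{a\nlr b\}\cap\mathcal A$ if and only if each cluster of its restriction $\omega$ to $G$ that meets $W$ is attached to just one of $a$ and $b$, and those that also meet $A$ are attached to $a$. Each $\omega$ has $2^{N_{W,A}(\omega)}$ extensions of this kind. Each extension has $k(\omega)-N_W(\omega)+2$ clusters, and lies in $\mathcal V$ if and only if $W\nlr T$ in $\omega$. Thus $\mu(\mathcal V\mid\mathcal A)\to\nu(W\nlr T)$, and the lemma follows from \eqref{eq:square}.
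\end{proof}

For $q=1$, the next lemma is due to Feng \cite[Theorem 2]{Feng}, with exponent $1/3$. The reduction to graphs of degree three and the identity \eqref{eq:identity} are taken from that paper. We derive the identity by counting even subgraphs, in the manner of \cite{GJ}.

\begin{lem}\label{lem:path}
Let $O,A,T$ be sets of vertices of $G$ such that there is a path from $O$ to $A$. Then
\[
\phi_G^O(O\lr A,\ O\nlr T)\leq\phi^O_G(O\lr A)\,\max_\gamma\phi_G(O\cup\gamma\nlr T)^{\kappa/2},
\]
where the maximum is over paths $\gamma$ in $G$ from $O$ to $A$, including any of length zero.
\end{lem}

\begin{proof}
Identify $O$ to a single vertex $o$ and discard all loops. Replace each vertex $v$ of the resulting graph by a path $P_v$ with $\deg(v)+2$ vertices, and attach the edges incident to $v$ at distinct vertices of $P_v$. At one of the two spare vertices attach a new leaf $o^*$ if $v=o$. At the other attach a new leaf if $v$ belongs to the image of $A$, and let $A^*$ be the set of these leaves. Give all the new edges parameter $1$, call the resulting graph $G^*=(V^*,E^*)$, and let $T^*$ be the union of the paths $P_v$ over the image of $T$. The graph $G^*$ has maximum degree at most three. The original edges have the same law under $\phi_{G^*}$ as under $\phi^O_G$, and the events $O\lr A$ and $O\lr T$ correspond to $o^*\lr A^*$ and $o^*\lr T^*$.

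For $\omega\subseteq E^*$, let $\cE(\omega)$ be the set of $\eta\subseteq\omega$ in which every vertex outside $A^*$ has even degree. This is the kernel of the boundary map $\mathbb F_2^\omega\to\mathbb F_2^{V^*\setminus A^*}$, so that
\[
|\cE(\omega)|=2^{|\omega|-|V^*\setminus A^*|+k'(\omega)},
\]
where $k'(\omega)$ is the number of clusters that do not meet $A^*$. Consider the sets $\eta\subseteq\omega$ whose vertices of odd degree outside $A^*$ consist exactly of $o^*$. They form a coset of $\cE(\omega)$ if $o^*\lr A^*$, and there are none otherwise. Since degrees are at most three and $o^*$ and the vertices of $A^*$ are leaves, the component of $o^*$ in such an $\eta$ is a self-avoiding path $\gamma$ from $o^*$ to $A^*$, and $\eta\setminus\gamma\in\cE(\omega\setminus\gamma)$. Conversely, if $\gamma\subseteq\omega$ is such a path, then no element of $\cE(\omega\setminus\gamma)$ has an edge incident to $\gamma$, so this decomposition is a bijection. Write $W_\gamma$ for the vertex set of $\gamma$ and $|\gamma|$ for its number of edges. Since $k'(\omega\setminus\gamma)-k'(\omega)=N_{W_\gamma,A^*}(\omega\setminus\gamma)$, we obtain
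\begin{equation}\label{eq:identity}
\mathbf 1(o^*\lr A^*)=\sum_\gamma\mathbf 1(\gamma\subseteq\omega)\frac{|\cE(\omega\setminus\gamma)|}{|\cE(\omega)|}=\sum_\gamma\mathbf 1(\gamma\subseteq\omega)\,2^{N_{W_\gamma,A^*}(\omega\setminus\gamma)-|\gamma|}.
\end{equation}

Let $\rho(\gamma)$ be the $\phi_{G^*}$-expectation of the term indexed by $\gamma$, so that $\sum_\gamma\rho(\gamma)=\phi^O_G(O\lr A)$. Let $\nu_\gamma$ be the measure of Lemma \ref{lem:colour} for the sets $W_\gamma$ and $A^*$ in the graph $G^*\setminus\gamma$, from which the edges of $\gamma$ have been removed. If $\gamma\subseteq\omega$, then $k(\omega)=k(\omega\setminus\gamma)-N_{W_\gamma}(\omega\setminus\gamma)+1$. Hence, when $\phi_{G^*}$ is weighted by the term indexed by $\gamma$, the image of the weighted measure under $\omega\mapsto\omega\setminus\gamma$ is $\rho(\gamma)\nu_\gamma$. Moreover, if $\gamma\subseteq\omega$, then $o^*\nlr T^*$ in $\omega$ if and only if $W_\gamma\nlr T^*$ in $\omega\setminus\gamma$. Lemma \ref{lem:colour} now gives
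\[
\phi_G^O(O\lr A,\ O\nlr T)=\sum_\gamma\rho(\gamma)\,\nu_\gamma(W_\gamma\nlr T^*)\leq\sum_\gamma\rho(\gamma)\,\phi^{W_\gamma}_{G^*\setminus\gamma}(W_\gamma\nlr T^*)^{\kappa/2}.
\]
The edges of $\gamma$ become loops when $W_\gamma$ is identified to a point. Also, the vertices $v$ for which $P_v$ meets $\gamma$ form a connected subset of $G/O$, whose preimage in $G$ contains $O$ and a path $\bar\gamma$ from $O$ to $A$. Therefore
\begin{align*}
\phi^{W_\gamma}_{G^*\setminus\gamma}(W_\gamma\nlr T^*)&=\phi^{W_\gamma}_{G^*}(W_\gamma\nlr T^*)\leq\phi_{G^*}(W_\gamma\nlr T^*)\\
&\leq\phi_G^O(O\cup\bar\gamma\nlr T)\leq\phi_G(O\cup\bar\gamma\nlr T),
\end{align*}
which completes the proof.
\end{proof}

Lemma \ref{lem:path} lets us extend a cluster along a tube, with errors that add from one step to the next. The errors of disjoint tubes multiply, and this gives the next lemma. The use of the sets $gF_s$, $g\in\Sym$, to steer a cluster goes back to \cite{GM}.

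\begin{lem}\label{lem:renorm}
There exist an integer $k\geq2$ and $\delta\in(0,1)$ such that, for all $p\in[0,1]$ and $s\geq1$,
\[
\eps_p(s)\leq\delta\quad\Longrightarrow\quad\eps_p(ks)\leq\delta.
\]
\end{lem}

\begin{proof}
Write $|\cdot|$ for the Euclidean norm, and set
\[
R=d(3d+1)^2,\quad L=R+4d,\quad m=\lceil4/\kappa^2\rceil,\quad k=20Lm,\quad J=5dk.
\]
We first claim that
\begin{equation}\label{eq:steer}
\text{if }u\in\R^d\text{ and }|u|\leq(R+1)s,\text{ then }\max_{y\in gQ_s}|u+y|\leq Rs\text{ for some }g\in\Sym.
\end{equation}
By symmetry we may assume that all coordinates of $u$ are nonpositive and that $u_1=-\|u\|_\infty$, and take $g$ to be the identity. Every $y\in Q_s$ satisfies $|y|^2\leq Rs^2$ and
\[
\langle u,y\rangle\leq-(3d-1)s\|u\|_\infty+(d-1)s\|u\|_\infty\leq-2s|u|.
\]
Thus $|u+y|^2\leq(|u|-2s)^2+Rs^2\leq(R-1)^2s^2+Rs^2\leq R^2s^2$, as claimed.

Next we consider a single tube. Let $x,v\in\Z^d$ with $|v|\leq Js$, and let $O$ be a lattice path in $\La_{2s}(x)$ from $x$ to $\partial\La_{2s}(x)$. Let $U$ be the set of lattice points within $\ell^\infty$-distance $Ls$ of the segment $[x,x+v]$, and let
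\[
A_j=\bigl\{y\in\Z^d:|y-x-jv/J|\leq Rs\bigr\},\qquad0\leq j\leq J.
\]
Suppose that $j<J$ and that $\gamma$ is a path in $U$ from $O$ to a vertex $a\in A_j$. The set $O\cup\gamma$ is connected and has $\ell^\infty$-diameter at least $2s$, so it contains the translate by $a$ of an arm of radius $s$. We have $\La_{4ds}(a)\subseteq U$, and by \eqref{eq:steer} we have $a+gQ_s\subseteq A_{j+1}$ for some $g\in\Sym$. It follows by symmetry and comparison of boundary conditions that $\phi^0_{U,p}(O\cup\gamma\nlr A_{j+1})\leq\eps_p(s)$. Lemma \ref{lem:path}, applied in the graph induced by $U$, gives
\[
\phi^O_U(O\lr A_j,\ O\nlr A_{j+1})\leq\eps_p(s)^{\kappa/2}.
\]
Since $x\in O\cap A_0$, summing over $j$ shows that $\phi^O_U(O\nlr A_J)\leq J\eps_p(s)^{\kappa/2}$. By \eqref{eq:unwire},
\begin{equation}\label{eq:tube}
\phi^0_{U,p}(O\nlr A_J)\leq J\eps_p(s)^{\kappa^2/2}.
\end{equation}

Now let $\Gamma$ be an arm of radius $ks$, and let $y$ be its first vertex on $\partial\La_{ks/2}$. If $|y_i|\geq ks/4$ for some $i\geq2$, put $\ell(w)=\pm w_i$ and $v=3dks\,e_1$. Otherwise $|y_1-y_2|\geq ks/4$, and we put $\ell(w)=\pm(w_1-w_2)$ and $v=3dks(e_1+e_2)$. In both cases we choose the sign so that $\ell(y)\geq ks/4=5Lms$, and in both cases
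\[
\ell(v)=0,\qquad v\in F_{ks},\qquad|v|\leq Js.
\]
The integer-valued function $\ell$ changes by at most one along each edge. For $1\leq i\leq m$ we may therefore choose $x_i\in\Gamma\cap\La_{ks/2}$ with $\ell(x_i)=5Lis$. Let $O_i$ be the part of $\Gamma$ from $x_i$ until its next visit to $\partial\La_{2s}(x_i)$, and let $U_i$ be the tube associated with $x_i$ and $v$.

Since $|\ell-\ell(x_i)|\leq2Ls$ on $U_i$, these tubes are disjoint. They lie in $\La_{4dks}$, and the final set $A_J$ of each of them lies in $v+\La_{ks}\subseteq Q_{ks}$. Under $\phi^0_{\La_{4dks},p}$, the law of the configuration in $U_i$ given all the other edges dominates $\phi^0_{U_i,p}$. Hence \eqref{eq:tube} gives
\[
\phi^0_{\La_{4dks},p}(\Gamma\nlr Q_{ks})\leq\bigl(J\eps_p(s)^{\kappa^2/2}\bigr)^m\leq J^m\eps_p(s)^2.
\]
The lemma follows with $\delta=J^{-m}$.
\end{proof}

As in \cite{Hutchcroft}, we now use sharpness to turn an inequality between scales into a bound at each fixed scale for $p<p_c$, and then let $p\uparrow p_c$.

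\begin{proof}[Proof of Theorem \ref{thm:miss}]
Take $k$ and $\delta$ from Lemma \ref{lem:renorm}, and let $p<p_c$. Every vertex of $\La_r$ is at $\ell^\infty$-distance greater than $r$ from $Q_r$, so that
\[
1-\eps_p(r)\leq|\La_r|\,\pi_p(r)\to0\qquad\text{as }r\to\infty
\]
by the theorem of Duminil-Copin, Raoufi, and Tassion. If $\eps_p(s)\leq\delta$ for some $s$, then Lemma \ref{lem:renorm} gives $\eps_p(k^js)\leq\delta$ for every $j\geq0$, a contradiction. Thus $\eps_p(s)>\delta$ for all $p<p_c$ and $s\geq1$. For fixed $s$, the function $p\mapsto\eps_p(s)$ is a maximum of finitely many continuous functions, so $\eps_{p_c}(s)\geq\delta$.
\end{proof}

It remains to prove Proposition \ref{prop:flat}. Call an integer $t\geq1$ \textbf{regular} if
\[
\pi(j)\leq2\kappa^{-1}(t/j)^{1/4}\pi(t)\qquad\text{for all }1\leq j\leq t.
\]
Since $\pi(1)\geq p_c/q$, there is a constant $C_0$ such that every regular $t$ satisfies
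\begin{equation}\label{eq:regular}
\sum_{j=0}^t\pi(j)^2\leq C_0\,t\,\pi(t)^2.
\end{equation}
Let $c_0=\kappa/(2|\Sym|)$. We will apply the following second moment estimate twice. It plays the role of \cite[Lemmas 5 and 6]{Feng}.

\begin{lem}\label{lem:second}
There exist $c_1>0$ and $C_1<\infty$ such that the following holds. Let $t$ be regular, let $m\geq1$ and $\beta>0$, let $\gamma$ be an arm of radius $5mt$, and let $T\subseteq\Z^d$. Let $\mu$ be either $\phi^0_{p_c}$ or $\phi^0_{\La_n,p_c}$ with $n\geq6mt$. Suppose that for each $x\in\gamma$ there is an event $\mathcal G_x\subseteq\{x\lr\partial\La_t(x)\}$, determined by the edges of $\La_t(x)$, such that
\begin{enumerate}
\item[(a)] with $\mu$-probability at least $1-\beta$, the conditional probability of $\mathcal G_x$ given all the edges not in $\La_t(x)$ is at least $c_0\pi(t)$;
\item[(b)] $\mu(\mathcal G_x,\ x\nlr T)\leq\beta\pi(t)$.
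\end{enumerate}
Then $\mu(\gamma\nlr T)\leq e^{-c_1m}+C_1m\beta$.
\end{lem}

\begin{proof}
For $0\leq r\leq5mt$, choose $x_r\in\gamma$ with $\|x_r\|_\infty=r$. For $1\leq i\leq m$, let
\[
X_i=\{x_r:4it\leq r<4it+t\},\qquad Z_i=\sum_{x\in X_i}\mathbf 1(\mathcal G_x).
\]
Let $\cF_i$ be generated by the edges of the boxes $\La_t(x)$ with $x\in X_1\cup\dots\cup X_i$, and let $\cF_0$ be trivial. Boxes corresponding to different values of $i$ are disjoint. Write $\lambda=t\pi(t)$.

Let $x_r,x_{r'}\in X_i$ and $j=\lfloor|r-r'|/3\rfloor$. If $j\geq1$, the boxes $\La_j(x_r)$ and $\La_j(x_{r'})$ are disjoint, and comparison with the wired measure in each of them gives
\[
\mu(\mathcal G_{x_r}\cap\mathcal G_{x_{r'}}\mid\cF_{i-1})\leq\pi(j)^2.
\]
This is trivially true for $j=0$ as well. For fixed $r$, each value of $j$ arises from at most six values of $r'$, so \eqref{eq:regular} gives $\mu[Z_i^2\mid\cF_{i-1}]\leq6C_0\lambda^2$.

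Let $\mathcal B_x$ be the exceptional event in (a). Then
\[
\mu[Z_i\mid\cF_{i-1}]\geq c_0\pi(t)\sum_{x\in X_i}\bigl(1-\mu(\mathcal B_x\mid\cF_{i-1})\bigr).
\]
By Markov's inequality, the right-hand side is at least $c_0\lambda/2$ outside an $\cF_{i-1}$-measurable event of probability at most $2\beta$. Outside this event, the Paley--Zygmund inequality gives
\[
\mu(Z_i\geq c_0\lambda/4\mid\cF_{i-1})\geq c_1:=\frac{c_0^2}{96C_0}.
\]
It follows that
\[
\mu\bigl(Z_i<c_0\lambda/4\text{ for all }i\bigr)\leq e^{-c_1m}+2m\beta.
\]
If $\gamma\nlr T$ and $Z_i\geq c_0\lambda/4$ for some $i$, then $\mathcal G_x\cap\{x\nlr T\}$ occurs for at least $c_0\lambda/4$ of the $mt$ points $x\in X_1\cup\dots\cup X_m$. By (b) and Markov's inequality, this has probability at most $4m\beta/c_0$. The lemma follows with $C_1=2+4/c_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
We choose the constants in the following order. Take an integer $m\geq1$ and $\beta\in(0,1)$ such that
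\[
e^{-c_1m}+C_1m\beta\leq\delta/2,
\]
and set $\zeta=\kappa\beta^{2|\Sym|}/2$. Take an integer $m'\geq1$ and $\beta'\in(0,1)$ such that
\[
e^{-c_1m'}+C_1m'\beta'\leq\zeta^{2/\kappa^2}.
\]
Finally, let $M=150dmm'$, and take $\alpha\in(0,1/4]$ such that $(2M)^\alpha\leq1+\beta'$.

Suppose that $N\geq M$ satisfies \eqref{eq:record}, and define four scales by
\[
t'=\lfloor N/M\rfloor,\qquad t=5m't',\qquad s=5mt,\qquad n=3ds.
\]
Then $2n=Mt'\leq N\leq2Mt'$. For $u\in\{t',t\}$ and $1\leq j\leq u$, \eqref{eq:record} gives
\[
\psi(j)\leq(N/u)^\alpha(u/j)^\alpha\psi(N)\leq2(u/j)^{1/4}\psi(u),
\]
so $t'$ and $t$ are regular by \eqref{eq:compare}. It also gives
\begin{equation}\label{eq:flat}
\psi(t')-\psi(N)\leq\beta'\psi(N)\leq\beta'\pi(t').
\end{equation}
Write $\mu_0=\phi^0_{\La_n,p_c}$.

\medskip
\noindent\emph{Step 1: Connections to distance $t$ extend to the boundary under the free measure.}
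Let $\gamma$ be an arm of radius $t$. We apply Lemma \ref{lem:second} with parameters $t',m',\beta'$, taking $\mu=\phi^0_{p_c}$, $T=\partial\La_n$ and $\mathcal G_x=\{x\lr\partial\La_{t'}(x)\}$. Condition (a) follows from \eqref{eq:compare}. Condition (b) follows from \eqref{eq:flat}, since for $x\in\La_t$ the event $x\lr\partial\La_N(x)$ implies $x\lr\partial\La_n$. Thus
\[
\phi^1_{\La_n,p_c}(\gamma\nlr\partial\La_n)\leq\phi^0_{p_c}(\gamma\nlr\partial\La_n)\leq\zeta^{2/\kappa^2},
\]
and $\mu_0(\gamma\nlr\partial\La_n)\leq\zeta^{2/\kappa}$ by \eqref{eq:unwire}. Every path from $0$ to $\partial\La_t$ contains an arm of radius $t$, so Lemma \ref{lem:path} with $O=\{0\}$ yields
\begin{equation}\label{eq:extend}
\mu_0(0\lr\partial\La_t,\ 0\nlr\partial\La_n)\leq\zeta\,\mu_0(0\lr\partial\La_t)\leq\zeta\pi(t).
\end{equation}

\medskip
\noindent\emph{Step 2: Choosing a direction.}
Let $\omega_{\rm in}$ be the configuration on the edges of $\La_t$, and let $\omega_{\rm out}$ be the configuration on the other edges of $\La_n$. For $g\in\Sym$, define
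\[
\mathcal G^g=\bigl\{\mu_0(0\lr gF_s\mid\omega_{\rm in})\geq1-\beta\bigr\},\qquad
\mathcal H^g=\bigl\{\mu_0(\mathcal G^g\mid\omega_{\rm out})<c_0\pi(t)\bigr\}.
\]
The event $\mathcal G^g$ is increasing, is determined by $\omega_{\rm in}$, and is contained in $\{0\lr\partial\La_t\}$. Consequently $\mathcal H^g$ is a decreasing event determined by $\omega_{\rm out}$. Let
\[
\mathcal D=\{0\lr\partial\La_t\}\setminus\bigcup_{g\in\Sym}\mathcal G^g.
\]
The sets $gF_s$ cover $\partial\La_n$, so the FKG inequality for $\mu_0(\,\cdot\mid\omega_{\rm in})$ shows that $\mu_0(0\nlr\partial\La_n\mid\omega_{\rm in})\geq\beta^{|\Sym|}$ on $\mathcal D$. By \eqref{eq:extend},
\[
\mu_0(\mathcal D)\leq\beta^{-|\Sym|}\zeta\pi(t)=\tfrac12\kappa\beta^{|\Sym|}\pi(t).
\]
On the other hand, $\mu_0(0\lr\partial\La_t\mid\omega_{\rm out})\geq\kappa\pi(t)$ by \eqref{eq:compare}. On the event $\bigcap_g\mathcal H^g$ we therefore have
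\[
\mu_0(\mathcal D\mid\omega_{\rm out})\geq\kappa\pi(t)-|\Sym|c_0\pi(t)=\tfrac12\kappa\pi(t).
\]
Comparing the last two displays gives $\mu_0(\bigcap_g\mathcal H^g)\leq\beta^{|\Sym|}$. The events $\mathcal H^g$ are decreasing and have equal probabilities by symmetry, so a second application of the FKG inequality gives
\begin{equation}\label{eq:outside}
\mu_0(\mathcal H^{\rm id})\leq\beta.
\end{equation}

\medskip
\noindent\emph{Step 3: Every arm of radius $s$ is likely to be connected to $Q_s$.}
Let $\gamma$ be an arm of radius $s$. We apply Lemma \ref{lem:second} with parameters $t,m,\beta$, taking $\mu=\phi^0_{\La_{4ds},p_c}$, $T=Q_s$, and $\mathcal G_x$ to be the translate of $\mathcal G^{\rm id}$ by $x$. To check the hypotheses, fix $x\in\gamma$. Then $\La_n(x)\subseteq\La_{4ds}$, and conditioning $\mu$ on all the edges not in $\La_n(x)$ being closed gives the translate of $\mu_0$ by $x$.

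Closing these edges can only decrease the conditional probability of the increasing event $\mathcal G_x$ given the edges not in $\La_t(x)$. The exceptional event in (a) is therefore contained in the translate of $\mathcal H^{\rm id}$. This is a decreasing event determined by the edges of $\La_n(x)$, so it has $\mu$-probability at most $\beta$ by \eqref{eq:outside}. This proves (a).

Similarly, given any configuration in $\La_t(x)$ that belongs to $\mathcal G_x$, the FKG inequality and the definition of $\mathcal G^{\rm id}$ show that $x\lr x+F_s$ with conditional $\mu$-probability at least $1-\beta$. Since $x+F_s\subseteq Q_s$, we get $\mu(\mathcal G_x,\ x\nlr Q_s)\leq\beta\mu(\mathcal G_x)\leq\beta\pi(t)$, which is (b).

We conclude that $\mu(\gamma\nlr Q_s)\leq\delta/2$. As $\gamma$ was arbitrary, $\eps_{p_c}(s)\leq\delta/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exponents}]
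Let $\alpha\leq1/4$ be as in the proof of Theorem \ref{thm:main}. If $|K|>|\La_r|$, then $0\lr\partial\La_r$. If $\|x\|_\infty>2r$, then $\La_r$ and $\La_r(x)$ are disjoint, so that $\phi^1_{p_c}(0\lr x)\leq\pi(r)^2$. These two observations give (1).

For (2), recall that for any event $\mathcal A$ we have
\begin{equation}\label{eq:derivative}
\frac{d}{dp}\phi^1_{\La_n,p}(\mathcal A)=\frac1{p(1-p)}\sum_e\operatorname{Cov}\bigl(\mathbf 1(\mathcal A),\mathbf 1(e\in\omega)\bigr),
\end{equation}
where the sum is over the edges of $\La_n$. Each covariance is at most the probability of $\mathcal A$. Hence, for $p_c<p\leq(1+p_c)/2$,
\[
\theta(p)\leq\pi_p(n)\leq\exp\bigl(Cn^d(p-p_c)\bigr)\pi(n).
\]
Taking $n=\lceil(p-p_c)^{-1/d}\rceil$ proves (2) for these $p$, and larger $p$ are covered by increasing $C$.

For (3), let $0<p\leq p_c$, $\mu=\phi^1_{\La_{2n},p}$ and $f_n(p)=\mu(0\lr\partial\La_n)$. The decision tree inequality of \cite[Lemma 3.2]{DRT} states that
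\[
\sum_e\operatorname{Cov}_\mu\bigl(\mathbf 1(0\lr\partial\La_n),\mathbf 1(e\in\omega)\bigr)\geq\frac{n\,f_n(p)(1-f_n(p))}{4\max_{x\in\La_n}\sum_{j=0}^{n-1}\mu(x\lr\partial\La_j(x))}.
\]
The denominator is at most $4\sum_{j<n}\pi(j)\leq Cn^{1-\alpha}$, and $1-f_n(p)\geq(1-p_c)^{2d}$. By \eqref{eq:derivative}, we have $(\log f_n)'\geq cn^\alpha$ on $(0,p_c]$. Integrating, and using that $\pi_p(2n+1)\leq\pi_p(2n)\leq f_n(p)$, we obtain
\begin{equation}\label{eq:stretched}
\pi_p(n)\leq\exp\bigl(-c(p_c-p)n^\alpha\bigr)\qquad\text{for all }p<p_c\text{ and }n\geq2.
\end{equation}
The bound on $\chi(p)\leq\sum_x\pi_p(\|x\|_\infty)$ follows by summation.

To bound $\xi(p)$, fix $r\geq2$ and call $z\in\Z^d$ \emph{crossed} if $\La_r(rz)\lr\partial\La_{2r}(rz)$. Given the edges not in $\La_{2r}(rz)$, this has probability at most $h:=|\La_r|\pi_p(r)$. For $n>5r$, an open path from $0$ to $\partial\La_n$ gives a self-avoiding path of $j=\lfloor n/r\rfloor$ crossed sites starting at $0$. Among any $j$ sites, at least $9^{-d}j$ have pairwise disjoint boxes $\La_{2r}(rz)$. Thus, if $h\leq(4d)^{-9^d}$, then
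\[
\phi^1_p(0\lr\partial\La_n)\leq(2d)^jh^{9^{-d}j}\leq2^{-j},
\]
so that $\xi(p)\leq r/\log2$. Take $r=\lceil C(p_c-p)^{-2/\alpha}\rceil$ with $C\geq2$. Then \eqref{eq:stretched} gives $h\leq|\La_r|\exp(-cr^{\alpha/2})$, which is small enough when $C$ is large.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin, and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.}, 334:719--742, 2015.

\bibitem{BHK} J.~van~den Berg, O.~H\"aggstr\"om, and J.~Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms}, 29:417--435, 2006.

\bibitem{Biskup} M.~Biskup. Reflection positivity of the random-cluster measure invalidated for noninteger $q$. \emph{J. Stat. Phys.}, 92:369--375, 1998.

\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu, and V.~Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 54:1363--1413, 2021.

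\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math. (2)}, 189:75--99, 2019.

\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius, and V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\leq q\leq4$. \emph{Comm. Math. Phys.}, 349:47--107, 2017.

\bibitem{EGPS} D.~van Engelenburg, C.~Garban, R.~Panis, and F.~Severo. One-arm exponents of the high-dimensional Ising model. Preprint, 2025.

\bibitem{Feng} Y.~Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674, 2026.

\bibitem{Grimmett} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, Berlin, 2006.

\bibitem{GJ} G.~Grimmett and S.~Janson. Random even graphs. \emph{Electron. J. Combin.}, 16:R46, 2009.

\bibitem{GM} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A}, 430:439--457, 1990.

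\bibitem{Hutchcroft} T.~Hutchcroft. Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters. \emph{C. R. Math. Acad. Sci. Paris}, 354:944--947, 2016.

\bibitem{JLS} J.~Jiang, S.~Lang, and Y.~Sun. A connection inequality for the random-cluster model. arXiv:2610.26419, 2026.

\bibitem{KN} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397, 2024.

\bibitem{LMMRS} L.~Laanait, A.~Messager, S.~Miracle-Sol\'e, J.~Ruiz, and S.~Shlosman. Interfaces in the Potts model I: Pirogov--Sinai theory of the Fortuin--Kasteleyn representation. \emph{Comm. Math. Phys.}, 140:81--91, 1991.

\bibitem{Leder} J.~Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\geq2$. Lean 4 formalization produced by Claude under the direction of J.~Leder, 2026.

\bibitem{OpenAI} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, 2026.

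\bibitem{Pei} Y.~R. Pei. Polynomial one-arm decay for the critical Ising model in dimension three. arXiv:2612.12311, 2026.

\bibitem{WY} W.~Wu and S.~Yang. Continuity of the phase transition for the random-cluster model with $1<q<2$. arXiv:2612.37386, 2026.

\end{thebibliography}
}

\end{document}
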